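# Exact lifting for nonnegative rank and exponential lower bounds for monotone linear programs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the nonnegative rank of any nonnegative function $f$, composed with an index gadget of polynomial size $m$, is $m^{\Theta(\deg_+f)}$. The statement involves no approximation, additive shift or bound on coefficients. It yields an explicit monotone function in $\mathsf P$ that requires monotone linear programs of exponential size, which answers a question of de Oliveira Oliveira and Pudlák and of Hrubeš. The bound extends to circuits of general monotone LP gates, and to dag-like Lovász–Schrijver proofs with squares, products and rounding.

## 1. Introduction

The nonnegative rank $\operatorname{rk}_+M$ is the least number of nonnegative rank-one matrices that sum to $M$. For a monotone Boolean function $F$, put
$$M_+(F)_{a,b}=|\{i:a_i=1,\ b_i=0\}|,\qquad a\in F^{-1}(1),\ b\in F^{-1}(0).$$
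Up to polynomial factors, the size of the smallest monotone linear program computing $F$ is $\min_{\varepsilon>0}\operatorname{rk}_+(M_+(F)-\varepsilon)$, where $\varepsilon$ is subtracted from every entry [OP17, Hru20]. These programs simulate monotone circuits and real monotone span programs, and they solve bipartite matching.

Proving a superpolynomial lower bound for an explicit $F$ is Open Problem 1 of [OP17] and Open Problem 3 of [Hru20]. The difficulty is that $\varepsilon$ may be arbitrarily small.

For $f:\{\pm1\}^n\to\mathbb R_{\ge0}$, let $\deg_+f$ be the least $d$ such that $f$ is a nonnegative combination of conjunctions of at most $d$ literals. Let $f\circ\mathrm{IND}_m$ be the matrix with entries
$$f(y_{1,x_1},\dots,y_{n,x_n}),\qquad x\in[m]^n,\ y\in\{\pm1\}^{n\times m}.$$

### Previous results

- **Lifting.** Earlier lifting theorems for nonnegative rank need a margin. Chan, Lee, Raghavendra and Steurer [CLRS16] obtained quasipolynomial bounds. Göös et al. [GLMWZ16] treated multiplicative approximation. Kothari, Meka and Raghavendra [KMR17] obtained exponential bounds in terms of $\deg_+(f+1/n)$, for $f$ of mean one. The semidefinite bounds of [LRS15] and of Kothari and Lin [KL26] also become trivial as the margin tends to zero.
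- **Monotone linear programs.** Nonconstructive lower bounds are known [Hru20]. Part [Par26] lists the explicit problem as open in November 2026. For explicit matrices on $N$ variables, he proves a bound $N^{\Omega(\log N)}$ at shifts $\varepsilon\ge N^{-\gamma}$, where $\gamma<1/4$. Fleming et al. [FGGR22] proved upper bounds in terms of Sherali–Adams proofs.
- **Lovász–Schrijver proofs.** Exponential bounds are known for tree-like proofs [KI06] and for dag-like proofs using only lift-and-project cuts [Das05]. The record [She26] is titled *Exponential lower bounds for DAG-like Lovász–Schrijver proofs with squares*. The version available to us under that number is an unrelated paper, so we could not compare statements or methods. We claim no priority for an exponential $\mathrm{LS}_+$ bound as such.

### New results

A *$k$-atom* is a matrix $\operatorname{tr}(U(x)V(y))$, where $U(x)$ and $V(y)$ are positive semidefinite (psd) $k\times k$ matrices. Let $r_k(M)$ be the least number of $k$-atoms that sum to $M$. Thus $r_1=\operatorname{rk}_+$, and $r_2$ measures second-order cone factorizations.

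**Theorem 1 (exact lifting).** There is an absolute constant $m_0$ such that, for every nonzero $f:\{\pm1\}^n\to\mathbb R_{\ge0}$, every $k\ge1$ and every $m\ge\max\{m_0,(kn)^7\}$,
$$m^{(\deg_+f)/6000}\le r_k(f\circ\mathrm{IND}_m)\le m^{2\deg_+f}.$$

An *MLP gate* [OP17] computes
$$p\mapsto\max\{(c+B'p)^\top\xi:\ A\xi\le b+Bp,\ \xi\ge0\},\qquad B,B'\ge0.$$
By duality, this covers minimization gates too. The size of a circuit is the total number of gates, wires, and rows and columns of the matrices $A$. The circuit computes $F$ if all its programs have finite optima on Boolean inputs and its output is positive exactly on $F^{-1}(1)$.

**Theorem 2.** There is an explicit family of monotone functions $F$ in $\mathsf P$, on $N$ variables, with the following properties.

1. $\operatorname{rk}_+(M_+(F)-\varepsilon)\ge2^{\Omega(N^{1/22})}$, uniformly over all $\varepsilon>0$.
2. Every circuit for $F$ made of MLP gates with arbitrary real coefficients and arbitrary monotone real gates of fan-in two has size $2^{\Omega(N^{1/22})}$.

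Finally, consider proofs whose lines are real polynomial inequalities of degree at most two, as in [GHP02]. The axioms are the clause inequalities, $0\le v\le1$ and $\pm(v^2-v)\ge0$ for each variable $v$, and $\ell^2\ge0$ for each affine $\ell$. One may take a nonnegative combination of two lines, or multiply two affine lines. One may also infer any affine inequality implied over $\{0,1\}$ by two affine lines. This system contains $\mathrm{LS}_+$ and cutting planes.

**Theorem 3.** There are explicit unsatisfiable CNFs of size $O(N)$ whose dag-like refutations in this system have $2^{\Omega(N^{1/22})}$ lines.

### The idea

Faenza, Verdugo, Verschae and Villagra [FVVV25] show that LP hierarchies collapse under symmetry. They average over the stabilizer of a few coordinates to obtain points that are fixed on those coordinates and uniform on the rest. Sherali–Adams feasibility is then decided exactly by these points.

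These points resemble our normal form for the terms of an arbitrary factorization of the matrix $f\circ\mathrm{IND}_m$. To obtain it, we rescale rows and columns. Convex duality gives one rescaling that works for all terms, whatever their magnitudes. Each term then splits into few pieces that are fixed on a few coordinates and nearly uniform on the rest.

A Sherali–Adams functional is positive on these pieces up to an error of small *rank*. An error of small rank, unlike one of small norm, does not have to be compared with $\varepsilon$.

The rank test adapts the method of Razborov [Raz90] and of Pitassi and Robere [PR18]. Other borrowed ideas are credited where they are used.

## 2. Preliminaries

Fix $k,n,m$ as in Theorem 1, with $m_0$ sufficiently large, and fix $3000\le d\le n$. Put
$$u=\lfloor d/3000\rfloor,\qquad \Delta=m^{70u},\qquad D=2100u,\qquad J=1680u.$$
"Atom" means $k$-atom. An atom has rank at most $k^2$.

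Let $X=[m]^n$ and $Y=\{\pm1\}^{n\times m}$. We write $\mu$ for the uniform probability measure and $\mathbb E$ for the uniform average. Put $z_j=y_{j,x_j}$ and $z^T=\prod_{j\in T}z_j$. Functions of $z$ are viewed as matrices on $X\times Y$.

**Matrices on $X\times Y$ are always multiplied entrywise.** Thus $\operatorname{rank}(KK')\le\operatorname{rank}K\cdot\operatorname{rank}K'$, and an atom times a nonnegative rank-one matrix is an atom.

A *type* is a pair $(\sigma,\zeta)\in[m]^I\times\{\pm1\}^I$ with $I\subseteq[n]$. Write $|\sigma|=|I|$ and
$$X_\sigma=\{x:x_I=\sigma\},\quad Y_{\sigma,\zeta}=\{y:y_{j,\sigma_j}=\zeta_j\ \forall j\in I\},\quad C_{I,\zeta}=\mathbf 1[z_I=\zeta].$$
There are at most $(1+2nm)^w\le m^{2w}$ types with $|\sigma|\le w$. Moreover,
$$C_{I,\zeta}=\sum_{\sigma\in[m]^I}\mathbf 1_{X_\sigma\times Y_{\sigma,\zeta}}.\tag{1}$$

Let $\mathcal H$ be a set of real functions of $z$ that contains $1$. A *level-$d$ pseudo-expectation* for $\mathcal H$ is a linear functional $\tilde{\mathbb E}$ on functions of $z$ such that
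$$\tilde{\mathbb E}1=1,\qquad \tilde{\mathbb E}[hC_{I,\zeta}]\ge0\quad(h\in\mathcal H,\ |I|\le d).$$
Write $\tilde{\mathbb E}g=\mathbb E[\psi g]$. We assume no bound on $\psi$.

**Lemma 4.** Let $h\in\mathcal H$ and $|I|\le26u$. Let $\varphi$ be obtained from $\psi h$ by substituting $z_I=\zeta$. Then for all $|T|\le D$,
$$|\hat\varphi(T)|\le\hat\varphi(\emptyset)=2^{|I|}\tilde{\mathbb E}[hC_{I,\zeta}].$$

*Proof.* If $T$ meets $I$, the coefficient is zero. Otherwise $\hat\varphi(T)=2^{|I|}\tilde{\mathbb E}[hC_{I,\zeta}z^T]$. Split according to the value of $z_T$. Since $26u+D\le d$, this gives a signed sum of nonnegative numbers whose total is $\hat\varphi(\emptyset)$. ∎

Put $H=z_1\cdots z_n$.

**Lemma 5.**

(i) If $\hat\varphi(T)=0$ for all $|T|\le j$, then $\operatorname{rank}(H\varphi)\le m^{n-6j/7}$.

(ii) If a matrix $Q$ on $X_\sigma\times Y_{\sigma,\zeta}$ has mean $q\ne0$, then $\operatorname{rank}(HQ)\ge|X_\sigma|\,q^2/\|Q\|_\infty^2$.

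*Proof.* (i) The matrix $Hz^T=z^{[n]\setminus T}$ has at most $m^{n-|T|}$ distinct rows. Hence the rank is at most $\sum_{i>j}n^im^{n-i}\le m^n(n/m)^j$. Now use $n\le m^{1/7}$.

(ii) Let the rectangle have $a$ rows and $b$ columns. The rows of $H$ on it are orthogonal, so $H$ has operator norm $\sqrt b$ there. With $\rho=\operatorname{rank}(HQ)$, duality of the operator and trace norms gives
$$ab|q|=|\langle H,HQ\rangle|\le\sqrt{b\rho}\,\|HQ\|_F\le\sqrt{b\rho}\sqrt{ab}\,\|Q\|_\infty.\qquad∎$$

We use two standard forms of hypercontractivity on the cube $Y$ [OD14, Chapter 9]:
$$\sum_W\rho^{|W|}\hat p(W)^2\le\|p\|_{1+\rho}^2\quad(0\le\rho\le1),\qquad\quad \|p\|_2\le e^{\deg p}\|p\|_1.\tag{2}$$

## 3. Rescaling

Let $\Omega$ be a finite set. Call a closed convex cone $\mathcal K\subseteq\mathbb R_{\ge0}^\Omega$ *$\delta$-ubiquitous* if every set of measure greater than $\delta$ contains the support of a nonzero member of $\mathcal K$.

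**Lemma 6.** If $\mathcal K_i$ is $\delta_i$-ubiquitous for $i=1,\dots,r$, then $\bigcap_i\mathcal K_i$ is $(\sum_i\delta_i)$-ubiquitous.

*Proof.* Suppose $Z$ supports no nonzero member of the intersection. Work in $\mathbb R^Z$ and replace each $\mathcal K_i$ by $\mathcal K_i\cap\mathbb R^Z$. The convex cone $\sum_i\mathcal K_i^*$ has dual $\bigcap_i\mathcal K_i=\{0\}$, so it is all of $\mathbb R^Z$. Write $-\mathbf 1=\sum_ig_i$ with $g_i\in\mathcal K_i^*$.

The sets $\{g_i<0\}$ cover $Z$. The $i$-th set supports no nonzero member of $\mathcal K_i$, because such a member would have negative inner product with $g_i$. Hence $\mu(Z)\le\sum_i\delta_i$. ∎

The next lemma is a form of Forster's scaling [For02].

**Lemma 7.** Let $U$ map $\Omega$ to psd $k\times k$ matrices, and let $\emptyset\ne Z\subseteq\Omega$. There is a nonzero $s\ge0$, supported in $Z$, such that
$$s(\omega)U(\omega)\preceq\frac{k}{\mu(Z)}\,\mathbb E[sU]\qquad\text{for all }\omega.$$

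*Proof.* First suppose every $U(\omega)$ is positive definite. Minimize $\sum_{\omega\in Z}\log\operatorname{tr}(U(\omega)M)$ over $M\succ0$ with $\det M=1$. The minimum exists because the objective tends to infinity with $\operatorname{tr}M$.

Set $s(\omega)=1/\operatorname{tr}(U(\omega)M)$ on $Z$. The Lagrange condition is $\sum_ZsU=\lambda M^{-1}$. Multiplying by $M$ and taking traces gives $\lambda=|Z|/k$. The psd matrix $s(\omega)M^{1/2}U(\omega)M^{1/2}$ has trace one, so $s(\omega)U(\omega)\preceq M^{-1}$. This is the claim.

In general, apply this to $U+\eta\,\mathrm{Id}$, normalize $s$ to have sum one, and take a limit point as $\eta\to0$. ∎

A nonempty set $A\subseteq X_\sigma$ is *$\sigma$-spread* if $\mu(A\cap X_\tau)\le m^{-|\tau|/2}\mu(A)$ whenever $\tau$ and $\sigma$ have disjoint domains. The following argument is standard [GLMWZ16].

**Lemma 8.** If $Z\subseteq X$ and $\mu(Z)\ge m^{-w}$, then $Z$ contains a $\sigma$-spread set of measure at least $m^{-2w}$, for some $\sigma$ with $|\sigma|\le2w$.

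*Proof.* Choose $\sigma$ to maximize $m^{|\sigma|/2}\mu(Z\cap X_\sigma)$. By maximality, $Z\cap X_\sigma$ is $\sigma$-spread. The maximum is at least $m^{-w}$ and at most $m^{-|\sigma|/2}$. This gives both bounds. ∎

A psd-valued function $U$ on $X$ or $Y$ is *flat* if $U\preceq\Delta\,\mathbb EU$ everywhere. A function $U$ on $X$ is *$\sigma$-regular* if it is flat, vanishes outside $X_\sigma$, and satisfies
$$\mathbb E[U\mathbf 1_{X_\tau}]\preceq2k\,m^{-|\tau|/2}\,\mathbb EU\tag{3}$$
whenever $\tau$ and $\sigma$ have disjoint domains. For fixed $\sigma$, these conditions define a closed convex cone.

An atom $\operatorname{tr}(UV)$ is *regular of type $(\sigma,\zeta)$* if $|\sigma|\le26u$, $U$ is $\sigma$-regular, and $V$ is flat and vanishes outside $Y_{\sigma,\zeta}$. We write $st$ for the matrix $s(x)t(y)$.

**Proposition 9.** Let $P_1,\dots,P_r$ be atoms, with $r\le m^{10u}$. There are an $m^{-3u}$-ubiquitous cone $\mathcal K$ on $X$ and an $m^{-6u}$-ubiquitous cone $\mathcal L$ on $Y$ such that, for all $s\in\mathcal K$ and $t\in\mathcal L$, each $stP_i$ is a sum of at most $m^{52u}$ regular atoms.

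*Proof.* Write $P_i=\operatorname{tr}(U_iV_i)$. Let $\mathcal K_i$ consist of those $s\ge0$ for which
$$sU_i=\sum_{|\sigma|\le26u}U_{i,\sigma}\qquad\text{with each }U_{i,\sigma}\text{ $\sigma$-regular}.$$
This is a convex cone. It is closed because $0\preceq U_{i,\sigma}\preceq sU_i$ bounds the summands.

Suppose $\mu(Z)>m^{-13u}$. Lemma 8 gives a $\sigma$-spread set $Z'\subseteq Z$ with $|\sigma|\le26u$ and $\mu(Z')\ge m^{-26u}$. Apply Lemma 7 to $U_i$ on $Z'$. The resulting $sU_i$ is flat, and summing its pointwise bound over $Z'\cap X_\tau$ gives (3). So $\mathcal K_i$ is $m^{-13u}$-ubiquitous.

For each $i$ and each type with $|\sigma|\le26u$, let $\mathcal L_{i,\sigma,\zeta}$ consist of those $t\ge0$ for which $tV_i\mathbf 1_{Y_{\sigma,\zeta}}$ is flat. There are at most $m^{62u}$ such cones. Each is $m^{-68u}$-ubiquitous by Lemma 7, since $km^{68u}\le\Delta$.

Let $\mathcal K$ and $\mathcal L$ be the respective intersections. Lemma 6 gives their ubiquity. The decomposition is
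$$stP_i=\sum_{\sigma,\zeta}\operatorname{tr}\bigl(U_{i,\sigma}\cdot tV_i\mathbf 1_{Y_{\sigma,\zeta}}\bigr).\qquad∎$$

## 4. Positivity up to small rank

**Lemma 10.** Let $P$ be a regular atom whose type has domain $I$, and let $p=\mathbb EP$. Then
$$0\le P\le\Delta^2p,\qquad\sum_{\emptyset\ne T\subseteq[n]\setminus I}|\mathbb E[Pz^T]|\le p/2.$$

*Proof.* Write $P=\operatorname{tr}(UV)$ and $\bar V=\mathbb EV$. The first claim follows from flatness and $p=\operatorname{tr}(\mathbb EU\,\bar V)$.

Inverting $\bar V$ on its range, write $V=\bar V^{1/2}G\bar V^{1/2}$ with $0\preceq G\preceq\Delta\,\mathrm{Id}$ and $\mathbb EG\preceq\mathrm{Id}$. Since $|G_{ab}|\le(G_{aa}+G_{bb})/2$, each entry satisfies $|G_{ab}|\le\Delta$ and $\mathbb E|G_{ab}|\le1$. For $\rho=1/\log_2\Delta$, this gives $\|G_{ab}\|_{1+\rho}\le2$.

Fix $T\subseteq[n]\setminus I$ of size $j\ge1$. For $\tau\in[m]^T$, put
$$\hat G(\tau)=\mathbb E_y\Bigl[G(y)\prod_{i\in T}y_{i,\tau_i}\Bigr],\qquad \Pi_\tau=\bar V^{1/2}\,\mathbb E[U\mathbf 1_{X_\tau}]\,\bar V^{1/2}\succeq0.$$
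By (2), $\sum_\tau\|\hat G(\tau)\|_F^2\le4k^2(\log_2\Delta)^j$. The numbers $\operatorname{tr}\Pi_\tau$ sum to $p$, and by (3) each is at most $2km^{-j/2}p$. Cauchy–Schwarz gives
$$|\mathbb E[Pz^T]|=\Bigl|\sum_\tau\operatorname{tr}(\Pi_\tau\hat G(\tau))\Bigr|\le\sum_\tau\operatorname{tr}\Pi_\tau\,\|\hat G(\tau)\|_F\le p\,\theta^j,$$
where $\theta^2=8k^3m^{-1/2}\log_2\Delta$.

Since $\log_2\Delta\le n\log_2m$ and $kn\le m^{1/7}$, we have $(n\theta)^2\le8m^{-1/14}\log_2m\le1/9$. The sum over all $T$ is therefore at most $p\sum_{j\ge1}3^{-j}=p/2$. ∎

**Proposition 11.** Fix a level-$d$ pseudo-expectation for $\mathcal H$. Let $K=\sum_\ell h_\ell P_\ell$ have at most $m^{63u}$ terms, where $h_\ell\in\mathcal H$ and each $P_\ell$ is a regular atom. Then there are matrices $Q$ and $\Theta$ with
$$H\psi K=HQ+\Theta,\qquad\operatorname{rank}\Theta\le m^{n-1700u},\qquad\|Q\|_\infty\le m^{450u}\,\mathbb EQ.$$
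Moreover, $\mathbb EQ>0$ if some $P_\ell\ne0$ has a type for which $\tilde{\mathbb E}[h_\ell C_{I,\zeta}]>0$.

*Proof.* On the support of $P_\ell$ we have $z_I=\zeta$, so $\psi h_\ell$ agrees there with the function $\varphi_\ell$ of Lemma 4. Split its Fourier expansion at degree $D$, and set
$$Q=\sum_\ell\varphi_\ell^{\le D}P_\ell,\qquad\Theta=\sum_\ell H\varphi_\ell^{>D}P_\ell.$$
By Lemma 5(i), $\operatorname{rank}\Theta\le m^{63u}k^2m^{n-1800u}\le m^{n-1700u}$.

Let $\Lambda=\sum_\ell\hat\varphi_\ell(\emptyset)\,\mathbb EP_\ell$, a sum of nonnegative terms. Lemmas 4 and 10 give $\mathbb EQ\ge\Lambda/2$. At most $n^D$ subsets of $[n]$ have size at most $D$, so the same lemmas give $\|Q\|_\infty\le n^D\Delta^2\Lambda\le m^{440u}\Lambda$. Both remaining claims follow. ∎

## 5. Proof of Theorem 1

We need one more cone. The argument is in the spirit of Austrin and Håstad [AH11].

**Lemma 12.** The cone
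$$\mathcal L_0=\{t\in\mathbb R^Y:\ 0\le t\le2\,\mathbb Et,\ \ \hat t(W)=0\text{ for }1\le|W|\le J\}$$
is $(1-m^{-u})$-ubiquitous.

*Proof.* Let $\mu(Y\setminus Z)<m^{-u}$, and let $p$ be a polynomial on $Y$ of degree at most $J$. By Cauchy–Schwarz and (2),
$$\mathbb E[|p|\mathbf 1_{Y\setminus Z}]\le m^{-u/2}e^J\|p\|_1\le\tfrac12\|p\|_1.$$
Hence
$$\mathbb Ep\le\mathbb E[(p+|p|)\mathbf 1_Z]=\max\{\mathbb E[tp]:0\le t\le2\cdot\mathbf 1_Z\}.$$
By the separation theorem, a single $t$ with $0\le t\le2\cdot\mathbf 1_Z$ satisfies $\mathbb E[tp]=\mathbb Ep$ for all such $p$. This $t$ is a nonzero member of $\mathcal L_0$. ∎

The upper bound in Theorem 1 follows from (1) and the count of types.

The lower bound is trivial for constant $f$. Otherwise some $\hat f(T)$ with $T\ne\emptyset$ is nonzero. Correlating the rows of $f\circ\mathrm{IND}_m$ with the characters $\prod_{i\in T}y_{i,\tau_i}$ gives the matrix $\hat f(T)\mathbf 1[x_T=\tau]$, of rank at least $m$. So $r_k\ge m/k^2\ge m^{5/7}$, which suffices when $\deg_+f\le3000$.

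Now let $d=\deg_+f-1\ge3000$. Since $\deg_+f\le6000u$, it suffices to rule out a sum of at most $m^{10u}$ atoms. Suppose there is one.

Separate $f$ from the polyhedral cone generated by conjunctions of width at most $d$. Add a small multiple of $\mathbb E$ to the separating functional and normalize. This gives a level-$d$ pseudo-expectation for $\mathcal H=\{1\}$ with $\tilde{\mathbb E}f<0$. Put $g=\psi f$, so that $\hat g(\emptyset)<0$.

Take the cones $\mathcal K,\mathcal L$ of Proposition 9. The cone $\{s:0\le s\le2\,\mathbb Es\}$ is $\frac12$-ubiquitous, as indicator functions show. Lemmas 6 and 12 therefore give $s\in\mathcal K$ and $t\in\mathcal L\cap\mathcal L_0$ with
$$\mathbb Es=\mathbb Et=1,\qquad0\le s,t\le2.$$
Proposition 11, applied to $stf$, gives
$$st\,Hg=HQ+\Theta.\tag{4}$$

**Step 1: $|\hat g(I)|\le2\|Q\|_\infty$ whenever $|I|\le J$.**

Fix $\zeta\in\{\pm1\}^I$, and let $c$ be the mean of $g$ on the subcube $z_I=\zeta$. Since $\hat g(I)$ is a signed average of these means, it suffices to show $|c|\le2\|Q\|_\infty$.

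Choose $\sigma\in[m]^I$ so that $s$ has mean at least one on $X_\sigma$. Since $t\in\mathcal L_0$, its mean on $Y_{\sigma,\zeta}$ is one. Restrict all matrices to $X_\sigma\times Y_{\sigma,\zeta}$.

On this rectangle, $g-c$ is a combination of monomials $z^T$ with $\emptyset\ne T\subseteq[n]\setminus I$. If $j\in T$, then $Hz^T$ does not depend on $x_j$. Grouping the monomials by their least element shows that $H(g-c)$ has rank at most $n|X_\sigma|/m$. By (4),
$$H(c\,st-Q)=\Theta-st\,H(g-c).$$
This matrix has rank at most $|X_\sigma|(m^{-20u}+n/m)<|X_\sigma|/81$.

Suppose $|c|>2\|Q\|_\infty$. Then the mean of $c\,st-Q$ has absolute value at least $|c|/2$, and its entries have absolute value at most $9|c|/2$. Lemma 5(ii) gives rank at least $|X_\sigma|/81$, a contradiction.

**Step 2: conclusion.**

Put $Q'=Q-st\,g^{\le J}$ on $X\times Y$. By (4), $HQ'=st\,Hg^{>J}-\Theta$. Lemma 5(i) gives
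$$\operatorname{rank}(HQ')\le2m^{n-1440u}.$$
Since $t\in\mathcal L_0$, we have $\mathbb E[st\,z^T]=0$ for $1\le|T|\le J$. Hence
$$\mathbb EQ'=\mathbb EQ-\hat g(\emptyset)>\mathbb EQ\ge0.$$
By Step 1 and $n^J\le m^{240u}$,
$$\|Q'\|_\infty\le(1+8n^J)\|Q\|_\infty\le9m^{690u}\,\mathbb EQ'.$$
Lemma 5(ii), with the empty type, gives $\operatorname{rank}(HQ')\ge m^{n-1380u}/81$. This contradicts the upper bound. ∎

## 6. Dag-like derivations

A *line* is a matrix $L(x,y)=\alpha(x)+\beta(y)$, with arbitrary real functions $\alpha$ and $\beta$. A *derivation from $\mathcal H$ of size $S$* is a sequence of at most $S$ lines, each obtained by one of two rules. Below, $L'$ and $L''$ denote earlier lines or the constant $1$.

- **(a)** $L$ is a sum of at most $S$ terms, each of the form $Ph$ or $PL'L''$, where $P$ is an atom and $h\in\mathcal H$. Different terms may use different $P,h,L',L''$.
- **(b)** For some $L',L''$, we have $L\ge0$ wherever $L'\ge0$ and $L''\ge0$.

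A *refutation* is a derivation whose last line is negative everywhere.

**Theorem 13.** If $\mathcal H$ has a level-$d$ pseudo-expectation, then every refutation from $\mathcal H$ has size greater than $m^u/2$.

Fix the pseudo-expectation and put $\nu(K)=m^{-n}\operatorname{rank}(H\psi K)$. Then $\nu$ is subadditive, and $\nu(KK')\le\nu(K)\operatorname{rank}K'$.

Consider a rectangle $R=A\times B\subseteq X_\sigma\times Y_{\sigma,\zeta}$, where $\sigma$ has domain $I$ and $|I|\le2u$.

- Call $R$ *null* if $\tilde{\mathbb E}C_{I,\zeta}=0$. Lemmas 4 and 5(i) then give $\nu(\mathbf 1_R)\le m^{-1800u}$.
- Call $R$ a *test rectangle* if $\tilde{\mathbb E}C_{I,\zeta}>0$, $A$ is $\sigma$-spread, $\mu(A)\ge m^{-2u}$ and $\mu(B)\ge m^{-5u}$.

**Lemma 14.** Let $R$ be a test rectangle and $\varepsilon>0$. Let $K$ be a sum of at most $m^{10u}$ terms $Ph$, with $P$ an atom and $h\in\mathcal H$. Then $\nu(\mathbf 1_R(\varepsilon+K))>m^{-1000u}$.

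*Proof.* Take $\mathcal K,\mathcal L$ from Proposition 9 for the atoms of $K$. The cone $\{s:0\le s\le2\,\mathbb Es/\mu(A)\}$ is $\frac12\mu(A)$-ubiquitous, and $\frac12\mu(A)+m^{-3u}<\mu(A)$. By Lemma 6, this cone contains a nonzero $s\in\mathcal K$ supported in $A$. Likewise, there is a nonzero $t\in\mathcal L$ supported in $B$ with $t\le2\,\mathbb Et/\mu(B)$.

Both $s$ and $t$ are flat, and $s$ satisfies (3) because $A$ is spread. So $\varepsilon st$ is a nonzero regular atom of the type of $R$. Proposition 11 applies to $st(\varepsilon+K)$ and gives $\mathbb EQ>0$. By Lemma 5(ii),
$$\nu(\mathbf 1_R(\varepsilon+K))\ge\nu(st(\varepsilon+K))\ge m^{-900u}-m^{-1700u}.\qquad∎$$

The next lemma is modelled on the triangle lemma of Garg, Göös, Kamath and Sokolov [GGKS18].

**Lemma 15.** Suppose $L=\alpha+\beta$ is not negative throughout any test rectangle inside $X'\times Y'$. Then one can delete measure at most $m^{-u}$ from each of $X'$ and $Y'$, and partition the remaining rectangle into at most $m^{4u}$ rectangular cells, so that each cell is null or has $L$ equal to a sum of two nonnegative matrices of rank at most one.

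*Proof.* Call $\sigma$ *active* if $|\sigma|\le2u$ and $X'$ contains a $\sigma$-spread set of measure at least $m^{-2u}$. Among these sets choose $A_\sigma$ to minimize $\theta_\sigma=\max_{A_\sigma}\alpha$.

Keep $x\in X'$ if some active $\sigma$ has $x\in X_\sigma$ and $\alpha(x)\ge\theta_\sigma$, and assign it one such $\sigma(x)$. If the deleted rows had measure at least $m^{-u}$, Lemma 8 would give a qualifying spread set among them. The maximizer of $\alpha$ on that set would have been kept, a contradiction.

For each active $\sigma$ and each $\zeta$ with $\tilde{\mathbb E}C_{I,\zeta}>0$, delete the columns
$$B_{\sigma,\zeta}=\{y\in Y'\cap Y_{\sigma,\zeta}:\theta_\sigma+\beta(y)<0\}.$$
Since $L<0$ on $A_\sigma\times B_{\sigma,\zeta}$, the hypothesis forces $\mu(B_{\sigma,\zeta})<m^{-5u}$. The total deleted measure is at most $m^{4u}m^{-5u}$.

The cells are indexed by types and defined by $\sigma(x)=\sigma$ and $y\in Y_{\sigma,\zeta}$. On a non-null cell, $L=(\alpha-\theta_\sigma)+(\theta_\sigma+\beta)$, and both summands are nonnegative. ∎

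*Proof of Theorem 13.* Suppose $S\le m^u/2$. Start with $X'\times Y'=X\times Y$ and process the lines in order. We show that each line satisfies the hypothesis of Lemma 15, and then shrink $X'\times Y'$ as in that lemma.

Suppose the current line $L=\alpha+\beta$ is negative throughout a test rectangle $R=A\times B\subseteq X'\times Y'$. For any $L',L''$, the common refinement of their partitions divides $R$ into at most $m^{8u}$ cells. (The constant $1$ has the trivial partition.) On each non-null cell, $L'$ and $L''$ are nonnegative, and $L'L''$ has nonnegative rank at most four.

If $L$ follows by rule (b), every nonempty cell is null. Then $\nu(\mathbf 1_R)\le m^{8u-1800u}$, contrary to Lemma 14.

Suppose $L$ follows by rule (a). On $R$, each term $PL'L''$ is a sum of at most $4m^{8u}$ atoms and of its restriction to the null cells. Since $\operatorname{rank}(PL'L'')\le4k^2$, that restriction has $\nu\le4k^2m^{8u-1800u}$. Also, on $R$,
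$$-L=\varepsilon+(\max_A\alpha-\alpha)+(\max_B\beta-\beta),\qquad\varepsilon=-\max_RL>0.$$
Adding the expressions for $L$ and $-L$ gives $\mathbf 1_R(\varepsilon+K)=-K_0$, where $K_0$ collects the null parts. Here $K$ has at most $2+4Sm^{8u}\le m^{10u}$ terms $Ph$, and
$$\nu(K_0)\le4Sk^2m^{8u-1800u}\le m^{-1790u}.$$
This again contradicts Lemma 14.

Throughout the process, $X'$ and $Y'$ have measure at least $1/2$. So $X'\times Y'$ is itself a test rectangle of the empty type. The last line therefore cannot be negative everywhere. ∎

## 7. Applications

### The hard instance

Take an explicit cubic expander with vertex set $\mathcal V$ and edge set $[n]$. Thus $|\delta(W)|\ge\gamma|W|$ for $|W|\le|\mathcal V|/2$, with $\gamma>0$ constant. Choose signs $e_v$ with product $-1$. The Tseitin equations $z^{\delta(v)}=e_v$ are inconsistent. Put
$$h_v=-\mathbf 1[z^{\delta(v)}\ne e_v],\qquad\mathcal H=\{1\}\cup\{h_v:v\in\mathcal V\}.$$

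We recall Grigoriev's pseudo-expectation [Gri01]. Let $d=\lceil\gamma|\mathcal V|/4\rceil-4=\Omega(n)$. Set $\tilde{\mathbb E}z^{\delta(W)}=\prod_{v\in W}e_v$ for $|W|<|\mathcal V|/4$, and set all other moments to zero. This is well defined because the graph is connected.

Let $|I|\le d+3$. By expansion, the sets $W$ with $|W|<|\mathcal V|/4$ and $\delta(W)\subseteq I$ form a group under symmetric difference. On functions of $z_I$, the functional has density $\sum_Wz^{\delta(W)}\prod_{v\in W}e_v$, summed over this group. This is a character sum, so it vanishes unless every summand is $1$. It is therefore a probability density supported on assignments that satisfy each equation with $\delta(v)\subseteq I$.

Hence $\tilde{\mathbb E}C\ge0$ and $\tilde{\mathbb E}[h_vC]=0$ for every conjunction $C$ of width at most $d$.

Take $k=2$ and $m=(2n)^7$. For each vertex $v$, with edges $i,j,l$, list all $m^3$ equations $y_{i,a}y_{j,b}y_{l,c}=e_v$. The list has $N=\Theta(n^{22})$ equations. Let $F$ take a subset of the list and output $1$ exactly when it is inconsistent. This function is monotone, and Gaussian elimination puts it in $\mathsf P$.

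Each $x\in X$ gives a $1$-input $a(x)$, namely the Tseitin system on the variables $y_{j,x_j}$. Each $y\in Y$ gives a $0$-input $b(y)$, namely all listed equations that $y$ satisfies.

### Proof of Theorem 2

(1) On these inputs, $M_+(F)-\varepsilon$ equals $f\circ\mathrm{IND}_m$, where $f=-\sum_vh_v-\varepsilon$. If $f$ takes a negative value, there is no nonnegative factorization. Otherwise $\tilde{\mathbb E}f=-\varepsilon<0$ shows that $\deg_+f>d$. Theorem 1 gives the bound $m^{\Omega(n)}\ge2^{\Omega(N^{1/22})}$.

(2) Give each node $g$ of the circuit the line $L_g=g(b(y))-g(a(x))$. The output line is negative everywhere. We check that these lines form a derivation.

For the input belonging to equation $i$ at vertex $v$, rule (a) applies:
$$b_i(y)-a_i(x)=(1-a_i(x))\,b_i(y)+a_i(x)\,h_v.$$
A monotone real gate of fan-in two is an instance of rule (b).

For an MLP gate with data $A,B,B',b,c$, let $p(x)$ and $p'(y)$ be its input vectors on the $1$-input and the $0$-input. Choose an optimal primal solution $\xi(x)$ at $p(x)$ and an optimal dual solution $\eta(y)$ at $p'(y)$. Then
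$$\begin{aligned}L_g&=\eta^\top(b+Bp')-(c+B'p)^\top\xi\\&=\eta^\top(b+Bp-A\xi)+\xi^\top(A^\top\eta-c-B'p')+(B^\top\eta+B'^\top\xi)^\top(p'-p).\end{aligned}$$
By primal and dual feasibility, the first two terms are sums of nonnegative rank-one matrices. The third is a sum of earlier lines multiplied by nonnegative rank-one matrices. This is rule (a).

A circuit of size $S$ thus gives a refutation of size $O(S+N)$. Apply Theorem 13. ∎

### Proof of Theorem 3

Encode the Tseitin system as a 3-CNF. Introduce Boolean variables $p_{j,c}$, and regard the $y_{j,c}$ as Boolean variables. Take the clauses $\bigvee_cp_{j,c}$ for $j\in[n]$. For each Tseitin clause $\Gamma(z_i,z_j,z_l)$ and all $a,b,c\in[m]$, also take
$$\neg p_{i,a}\vee\neg p_{j,b}\vee\neg p_{l,c}\vee\Gamma(y_{i,a},y_{j,b},y_{l,c}).$$
This CNF is unsatisfiable and has size $O(N)$.

Given a refutation with $S$ lines, substitute $p_{j,c}=\mathbf 1[x_j=c]$. Affine forms become lines in the sense of Section 6. The axioms translate as follows.

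- The forms $v^2-v$ and $\sum_cp_{j,c}-1$ vanish.
- The forms $v$ and $1-v$ are atoms.
- A square $(\alpha+\beta)^2=\langle(\alpha,1),(1,\beta)\rangle^2$ is a $2$-atom.
- For a six-literal clause, expand "number of true literals minus one" over the $64$ assignments to its variables. Each indicator has rank at most one. Only the falsifying indicator $P$ has a negative coefficient, and $-P=Ph_v$ for the corresponding vertex $v$. So rule (a) applies.

Keep only the affine lines. Those inferred semantically follow by rule (b). For the other derived lines, unfold the nonnegative combinations and collect equal terms. Each is then a nonnegative combination of at most $S$ squares, vanishing forms, earlier affine lines, and products of two earlier affine lines. This is rule (a).

We obtain a refutation of size $O(S)$, and Theorem 13 applies. ∎

### Transitive polytopes

The main theorem of [FVVV25] states the following. Suppose $P\subseteq[0,1]^n$ has no integer point and is invariant under a $(d+1)$-transitive permutation group. Then its level-$d$ Sherali–Adams relaxation is nonempty exactly when $P$ meets every $(n-d)$-dimensional face of the cube. The same face test governs all the derivations of Section 6.

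**Corollary 16.** Let $P=\{w:h(w)\ge0\ \forall h\in\mathcal H\}$ be such a polytope, with $3000\le d<n$. Include $1$ and the box constraints in $\mathcal H$, and substitute $w_j=(1-z_j)/2$. If $P$ meets every $(n-d)$-dimensional face, then every refutation from $\mathcal H$ has size greater than $m^u/2$. Otherwise there is one of size at most $m^{2d}$.

*Proof.* In the first case, a Sherali–Adams solution extends linearly to a level-$d$ pseudo-expectation, and Theorem 13 applies. In the second, Farkas' lemma and Carathéodory's theorem express $-1$ as a nonnegative combination of at most $n^{d+1}$ products $hC_{I,\zeta}$ with $|I|\le d$. Expand each product by (1). ∎

**Scope.** We have not optimized the constants. The proofs require psd blocks of order at most $m^{1/7}/n$, so they give no bound on unrestricted psd rank.
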